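\documentclass[a4paper, 11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\at}{\operatorname{at}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}

\title{The cycles of a random 2-factor\\ of a deterministic expander}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be any $d$-regular graph on $n$ vertices whose nontrivial eigenvalues are at most $d^{1-c}$ in absolute value and whose balls of radius $c\log_d n$ contain at most one cycle, where $d\ge d_0(c)$ is fixed. The non-bipartite Ramanujan graphs of Lubotzky, Phillips, and Sarnak are examples. We prove that the long cycles of a uniformly random 2-factor of $G$ obey the Ewens sampling formula with parameter $\frac12$, with a multiplicative error term, and so have a Poisson--Dirichlet limit. If $G$ also has few short cycles, then the number of cycles is asymptotically normal, and the 2-factor is a Hamilton cycle with probability $(1+o(1))\frac12\sqrt{\pi/n}\,\Lambda(G)$, where $\Lambda(G)$ is an explicit product over the short cycles of $G$. The proof writes the effect of merging two cycles as a bilinear form in the exterior square of the adjacency matrix.
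\end{abstract}

\section{Introduction}

A Hamilton cycle is a connected 2-factor, and 2-factors are much easier to find and to count than Hamilton cycles. Frieze, Jerrum, Molloy, Robinson, and Wormald \cite{fjmrw} exploited this in random regular graphs, where a polynomial proportion of the 2-factors are connected. Adler and Haber \cite{ah} recently showed that the proportion has order $n^{-1/2}$, found its limit law, and proved that the number of cycles is asymptotically normal with mean and variance about $\frac12\log n$. These results rest on the small subgraph conditioning method of Robinson and Wormald \cite{rw}, which averages over all regular graphs and says nothing about any specified one.

For a specified sparse graph much less is known. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy, and Sudakov \cite{dmmps} proved that a regular graph is Hamiltonian if its degree exceeds its nontrivial eigenvalues by a large constant factor; see \cite{bj,muy} for existence under weaker expansion. Krivelevich \cite{kriv} counted the Hamilton cycles of pseudorandom graphs of growing degree to within a factor $e^{o(n)}$. The bound $O((n\log d)/d)$ of Christoph et al.\ \cite{christoph} on the number of cycles in a random cycle-factor holds in every regular graph, but is linear in $n$ when $d$ is fixed. In statistical physics a random 2-factor is a fully packed loop model. There the long loops on a fixed high-dimensional graph are predicted to have a Poisson--Dirichlet law \cite{guw,nahum}, by analogy with Schramm's theorem on random transpositions \cite{schramm}.

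This raises the question: \emph{are the laws found for random regular graphs consequences of expansion?} We show that for large fixed degree they are, down to the constant in the probability of a Hamilton cycle. To our knowledge these are the first such results for deterministic expanders of bounded degree.

Throughout, $G$ is a \emph{$c$-expander}: a graph satisfying the two conditions in the abstract (Section~\ref{sec:model}). Its degree $d$ is a large constant, $N_\ell$ is its number of $\ell$-cycles, $F$ is a uniformly random 2-factor of $G$, and $X$ is the number of cycles of $F$.

Our first result (Theorem~\ref{thm:ewens}) is that, given the lengths of the cycles of $F$ of length at most $n^\beta$, the longer cycles are distributed as in the complete graph. The probability of every event is determined up to a factor $1+o(1)$ and an additive error $n^{-K}$. Here $\beta$ may be arbitrarily small and $K$ arbitrarily large, provided that $d$ is large enough. In particular, the cycle lengths divided by $n$ converge to the Poisson--Dirichlet law $\mathrm{PD}(\frac12)$ (Corollary~\ref{cor:pd}).

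Second, suppose that $\sum_{\ell\le\log n}N_\ell(d-1)^{-\ell}$ is at most a small multiple of $\log n$; in a random regular graph this sum is $O_p(\log\log n)$. Then $X$ is asymptotically normal, and
\[
\Prob(X=1)=\bigl(1+o(1)\bigr)\,\frac12\sqrt{\frac\pi n}\prod_{1\le \ell\le\log n}e^{1/(2\ell)}\Bigl(1-\frac1{(d-1)^\ell+(-1)^\ell}\Bigr)^{N_\ell}
\]
(Theorem~\ref{thm:ham}). Thus the random limit in \cite{ah} comes from a formula valid for each graph separately. If moreover the girth is at least $\log\log n$, the probability is determined by the number $\st(G)$ of spanning trees (Corollary~\ref{cor:trees}):
\[
\Prob(X=1)=\bigl(1+o(1)\bigr)\,\frac12\sqrt{\frac{\pi(d-2)\st(G)}{s_d^{\,n}}},\qquad s_d=\frac{(d-1)^{d-1}}{(d^2-2d)^{d/2-1}}.
\]
Related determinants occur in a non-rigorous saddle-point estimate of Higuchi \cite{higuchi}.

Third, both results come from a counting statement (Proposition~\ref{prop:merge}): merging two long cycles of a spanning 2-regular graph hardly changes its number of labelled embeddings in $G$. The usual switching of two edges is unavailable, since $G$ may have no cycle shorter than $c\log_dn$. Instead we colour long arcs red and blue, so that two chosen paths change colour many times, and antisymmetrise over the two ways of joining them at each change. The difference of the two counts becomes a bilinear form between red and blue configurations. Its kernel is a tensor power of the exterior square of the adjacency matrix, in which the top eigenvalue cannot be paired with itself. Most of the work lies in bounding the $\ell^2$ norms of the two vectors.

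Some ingredients have precedents. Rearranging two parts of a spanning structure independently and then joining them by expansion is central to \cite{dmmps}. Short alternating paths in expanders are used to count matchings in \cite{gk,eno}. Lemma~\ref{lem:norm} is in the spirit of the adversarial random walks of \cite{dmoz}, and Section~\ref{sec:short} is a form of the Stein--Chen coupling method \cite{bhj}. Our proof needs $d$ to be large, so it does not supersede \cite{ah} for small degrees.

\section{Expanders, alternating walks, and the probability space}\label{sec:model}

Fix $0<c\le\frac14$. A simple $d$-regular graph $G$ on $n$ vertices, with adjacency matrix $A$, is a \emph{$c$-expander} if
\begin{itemize}
\item[(E1)] all eigenvalues of $A$ but the largest have absolute value at most $d^{1-c}$;
\item[(E2)] every ball of radius $g=\lfloor c\log_dn\rfloor$ induces at most one cycle.
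\end{itemize}
The non-bipartite graphs of \cite{lps} have eigenvalue bound $2\sqrt{d-1}$ and girth at least $\frac23\log_{d-1}n$. With high probability, a random $d$-regular graph has eigenvalue bound $2\sqrt{d-1}+1$ \cite{friedman} and at most one cycle in each ball of radius $\frac15\log_{d-1}n$ \cite[Lemma~2.1]{ls}. For large $d$, both are therefore $\frac15$-expanders.

Let $Z$ be the number of 2-factors of $G$. It is positive by Petersen's theorem. For odd $d$ one first removes a perfect matching, which exists in every regular graph of even order whose nontrivial eigenvalues are at most $d-2$ in absolute value \cite{ks}.

We also fix $0<\beta\le\frac1{20}$ and $K\ge1$. The degree $d$ is a constant, large in terms of $c,\beta,K$, and then $n\to\infty$. Constants in $O(\cdot)$ may depend on $c,\beta,K$ but not on $d$. Put
\begin{gather*}
\zeta=(\log d)^{-1/4},\quad \vartheta=2d^{-c},\quad \alpha=\beta/4,\quad \varepsilon=\min(\alpha,c^2)/10,\quad k=\lceil100c^{-1}\log_dn\rceil,\\
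L=\lfloor n^\beta\rfloor,\qquad a=\lfloor n^{1-\alpha}\rfloor,\qquad t=4\lceil n^{2\alpha}\rceil,\qquad q=(2t+1)(2k+2).
\end{gather*}
We write $f\lesssim h$ for $f\le n^{O(\zeta)}h$. Then $2^{O(k)}$, powers of $\log n$, and constants depending on $d$ are all $\lesssim1$, while $n^{O(\zeta)}$ is below any prescribed power of $n$ once $d$ is large. A cycle is \emph{tiny} if its length is at most $k$, \emph{short} if its length is at most $L$, and \emph{long} otherwise.

We shall use the bounds
\begin{equation}\label{eq:basic}
A^\ell(x,y)\le d^\ell\bigl(n^{-1}+d^{-c\ell}\bigr),\qquad \sum_{\ell\le11k}N_\ell\,d^{-\ell}\lesssim n^{1-c^2}.
\end{equation}
The first follows from (E1), and it handles the terms $\ell\ge g$ of the second. By (E2), the cycles shorter than $g$ have disjoint $\lfloor g/4\rfloor$-neighbourhoods, each of size $\gtrsim n^{c/4}$, which handles the other terms.

Given a 2-factor $F$, the other edges of $G$ are \emph{chords}. A \emph{random alternating walk} $z_0,z_1,\dots$ takes a uniform chord and a uniform edge of $F$ in turn, beginning with a chord unless we say otherwise. It never backtracks. Both steps are symmetric and stochastic, and the chord step has norm at most $(d^{1-c}+2)/(d-2)\le\vartheta$ on vectors of sum zero. So if $h$ of the first $i$ steps are chords, then for all vertex sets $D,D'$,
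\begin{equation}\label{eq:mix}
\sum_{u\in D}\Prob_u(z_i\in D')=\frac{|D||D'|}{n}+O\bigl(\vartheta^{h}\sqrt{|D||D'|}\bigr).
\end{equation}
In particular, after $k/4$ or more steps each vertex has probability $(1+O(n^{-3}))/n$.

A \emph{bridge} from $u$ to $u'$ is an alternating walk $u\,y_1y_1'\dots y_ky_k'\,u'$ whose edges $y_iy_i'$, its \emph{ports}, lie in $F$. With $b=2(d-2)$, there are $(1+O(n^{-3}))(d-2)b^k/n$ bridges from $u$ to $u'$. By \eqref{eq:mix}, we have the \emph{cutting rule}: if at least $k/4$ consecutive steps are deleted from a uniform bridge, the law of the two remaining segments is within a factor $1+o(1)$ of that of independent random alternating walks from $u$ and $u'$. The same rule applies to uniform alternating walks of other lengths with prescribed ends.

\begin{lemma}\label{lem:self}
Consider a random alternating walk with $O(k)$ steps, beginning with either kind of step. The probability that $z_i,\dots,z_{i'}$ is a cycle for some $i'>i\ge i_0$ is at most $O(d^{-1}\vartheta^{\lfloor i_0/2\rfloor})+n^{-c^2/5}$.
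\end{lemma}

\begin{proof}
Cycles of length at least $g$ contribute $\lesssim n^{-c^2/2}$ by \eqref{eq:mix}. A shorter cycle through $z_i$ is the unique cycle in the ball of radius $g$ about $z_{i-h}$, where $h=\min(i,\lfloor g/2\rfloor)$. If its length is $\ell$, the walk is on it at time $i$ with conditional probability $O(\ell\vartheta^{\lfloor h/2\rfloor})$. It then goes round it with probability at most $2(d-2)^{-\lfloor\ell/2\rfloor}$. Now sum over $i$.
\end{proof}

\section{Upper bounds and typical 2-factors}\label{sec:upper}

Let $E$ and $U$ be disjoint sets of edges, and let $D$ be the set of their vertices. For $F\supseteq E\cup U$, let $h(v)$ be the probability that the random alternating walk from $v$ is in $D$ at one of the times $1,\dots,2k$. By \eqref{eq:mix},
\begin{equation}\label{eq:exposed}
\sum_{v\in D}h(v)=O(\zeta^2|D|)\qquad\text{whenever } |D|\le\zeta^2n/k.
\end{equation}
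Call $U$ \emph{exposed} in $F$ if $\sum_{uu'\in U}(h(u)+h(u'))\le\zeta|U|$.

\begin{lemma}\label{lem:release}
If $|U|=O(k)$, then $\Prob(E\cup U\subseteq F,\ U\text{ exposed})\lesssim d^{-|U|}\,\Prob(E\subseteq F)$.
\end{lemma}

\begin{proof}
Given such an $F$, choose independently a uniform bridge between the ends of each edge of $U$. An edge \emph{succeeds} if the interior vertices of its bridge are distinct, are not in $D$, and are on no other bridge. By the cutting rule, visits to $D$ cause $O(\zeta|U|)$ failures in expectation. Repetitions within the first or last three quarters of a bridge cause $O(|U|/d)$, by Lemma~\ref{lem:self}.

Every other failure is a collision between two essentially independent walks. Let $f_i$ be the sum, over the $2|U|$ ends, of the law of $z_i$. A vertex is an end at most twice, so $\|f_i\|_2\le2|U|n^{-1/2}+2\vartheta^{i/2}|U|^{1/2}$. The expected number of collisions is thus $O\bigl((\sum_{i=1}^{2k}\|f_i\|_2)^2\bigr)=O(\vartheta|U|)$.

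With probability at least $\frac12$, therefore, the set $U'$ of successful edges has size $(1-O(\zeta))|U|$. Delete $U'$ and \emph{flip} its bridges, that is, take the symmetric difference with them. The result is a 2-factor $F^*\supseteq E$. Given $F^*$ and $U'$, each bridge is determined by its two end edges, which lie in $F^*$, and an alternating walk of $F^*$ with $2k-1$ steps and known ends. This leaves at most $8(d-2)b^{k-1}/n$ possibilities, and each was chosen with probability at most $2n/((d-2)b^k)$. So the total probability sent to $F^*$ from all $F$ is at most $2^{|U|}(16/b)^{(1-O(\zeta))|U|}\lesssim d^{-|U|}$.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $|E|=O(k)$ and $j=O(1)$. For $i\le j$ let $x_i,y_i$ be vertices and let $k\le\ell_i\le a$. The probability that $F$ contains $E$ and paths of length $\ell_i$ from $x_i$ to $y_i$, edge-disjoint from each other and from $E$, is $\lesssim d^{-|E|}n^{-j}$. (When $x_i=y_i$, a path means a cycle.)
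\end{lemma}

\begin{proof}
We count pairs consisting of $F$ and a system of paths, by induction on $j$. If $j=0$, then $E$ itself is exposed by \eqref{eq:exposed}, and Lemma~\ref{lem:release} applies.

Otherwise a longest path, say the first, contains a constant proportion of all the vertices involved. Mark $\lfloor\ell_1/k\rfloor$ disjoint windows of $k$ consecutive edges on it. By \eqref{eq:exposed} at least half are exposed, so one window position is exposed in at least half of the pairs. Apply Lemma~\ref{lem:release} with this window as $U$, keeping all the other edges, and sum over the systems. A 2-factor offers at most four choices for the two remnants of the first path. By \eqref{eq:basic}, at most $2d^k/n$ windows join their ends. The count is therefore $\lesssim1/n$ times the count without the first path.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $X^*$ be the number of cycles of $F$ that are not tiny. Then $\Prob(X^*\ge x)\le4^{-x}$ for all $x\ge n^{\varepsilon/3}$.
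\end{lemma}

\begin{proof}
Let $j=\lfloor\zeta^2x/(2k)\rfloor$ and divide $(k,2n/x]$ into dyadic ranges. For a sequence $R$ of at most $j$ ranges, let $M(R)$ be the expected number of sequences of distinct cycles of $F$ with lengths in those ranges. The union $D$ of such cycles satisfies \eqref{eq:exposed}.

Call one of the cycles \emph{removable} if the average of $h$ over it is at most $\zeta/4$. At least half of its windows of $k$ edges are then exposed. Removable cycles cover at least half of $D$, so in some range at least a quarter of the cycles are removable. By symmetry among the cycles of a range, and by Lemma~\ref{lem:release},
\[
M(R)\lesssim\sum_{r}M(R\setminus r)\sum_{\ell\in r}\frac8\ell\cdot d^{-k}\cdot n\cdot\frac{2d^k}{n}\lesssim\max_rM(R\setminus r).
\]
Here $r$ runs over the distinct ranges in $R$, the factor $n$ counts the paths of length $\ell-k$ in a 2-factor, and the last factor counts windows.

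Hence the expected number of sequences of $j$ distinct cycles with lengths in $(k,2n/x]$ is at most $n^{O(\zeta)j}$. If $X^*\ge x$, there are at least $(x/4)^j$ such sequences. Markov's inequality gives $\Prob(X^*\ge x)\le n^{-\varepsilon j/4}=\exp(-\Omega(x\sqrt{\log d}))$.
\end{proof}

We next show that nearby vertices of $G$ seldom lie on the same long stretch of $F$. A \emph{fork} at $u$ is a tree with at most $10k$ edges that is the union of two paths starting at $u$. A \emph{lasso} at $u$ has at most $11k$ edges and consists of a cycle and a path, possibly trivial, from $u$ to the cycle. In both cases $u$ is the \emph{root}.

The \emph{weight} of a subgraph with $s$ chords is $d^{-s}$. The paths of length $i$ from a vertex have total weight at most $3^i$. Therefore the forks and lassos through any one vertex have total weight $\lesssim1$.

The \emph{strands} of a fork are the components left when its chords are deleted. Given a path $I'\subseteq F$, a fork is \emph{$I'$-degenerate} if two of its strands are at distance at most $a$ in $F$, or if a strand not containing the root meets $I'$. We call $F$ \emph{typical} if, for all paths $I,I'\subseteq F$ with $q$ and at most $a$ vertices respectively, the lassos and $I'$-degenerate forks rooted in $I$ have total weight at most $qn^{-3\varepsilon}$.

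\begin{lemma}\label{lem:typical}
$F$ is typical with probability at least $1-n^{-K-3}$.
\end{lemma}

\begin{proof}
Call a fork \emph{open} if its strands are at distance more than $k$ from each other in $F$. Any other fork, together with a shortest path of $F$ between two strands, contains a lasso with the same root. The fork is recovered from the lasso by deleting that path and attaching at most three paths. So the forks at $u$ that are not open have weight $\lesssim$ that of the lassos at $u$.

Suppose that $F$ is not typical. Then for some $I,I'$ and some orientation of the cycles of $F$, one of the following families, rooted in $I$, has weight $\gtrsim qn^{-3\varepsilon}$:
\begin{enumerate}
\item the lassos;
\item the open forks with a non-root strand followed within $a$ steps by another strand;
\item the open forks with a non-root strand meeting $I'$.
\end{enumerate}
Fix a constant $j$. The members that meet a given set of $O(k^2)$ vertices have weight $\lesssim1$. Hence the $j$-tuples from this family whose members are at distance more than $k$ from each other in $F$ have weight $\gtrsim(qn^{-3\varepsilon})^j$.

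A \emph{gap} of such a tuple is a path of $F$ of length more than $k$ that meets the tuple exactly in its ends. Distinct gaps are edge-disjoint. In the first case there is a gap between any two consecutive roots on $I$, which gives $j-1$ gaps of length at most $q$. In the other cases $j-1$ root strands are followed by gaps of length at most $q$, and $j-1$ other strands are followed by gaps of length at most $a$.

For a fixed tuple of subgraphs of $G$, there are $\lesssim1$ ways to specify its edges in $F$ and the ends of these gaps. The sum of $d^{-|E(\Gamma)|}$ is $\lesssim n$ over all forks $\Gamma$, and $\lesssim n^{1-c^2}$ over all lassos by \eqref{eq:basic}. By Lemma~\ref{lem:paths}, the expected weight of the tuples having such gaps is
\[
\lesssim n^j(q/n)^{j-1}\bigl(n^{-c^2j}+(a/n)^{j-1}\bigr)\le2n^2\bigl(qn^{-10\varepsilon}\bigr)^j.
\]
Markov's inequality bounds the probability that $F$ is not typical by $\lesssim n^{2-7\varepsilon j}$. Take $j$ large.
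\end{proof}

\section{Merging two long cycles}\label{sec:merge}

For a 2-regular graph $H$ on $[n]$, let $\emb(H)$ count the bijections $[n]\to V(G)$ that send edges to edges. Let $\at(H)$ count those whose image is not typical.

\begin{proposition}\label{prop:merge}
Let $H$ have at most $n^{\varepsilon/2}$ cycles that are not tiny, and let $z_0$ be the number of automorphisms of the union of its tiny cycles. Obtain $H'$ by replacing two long cycles of $H$ with one cycle of the same total length. Then
\[
|\emb(H)-\emb(H')|\le n^{-\varepsilon}\bigl(\emb(H)+\emb(H')\bigr)+\at(H)+\at(H')+e^{-t}z_0Z.
\]
\end{proposition}

\subsection{Antisymmetrisation}

Choose a path with $q$ vertices on each of the two cycles. Divide each path into \emph{pieces} of $2k+2$ vertices, numbered $0,\dots,2t$, so that every piece has two copies. The two edges from piece $i-1$ to piece $i$ are the \emph{joints} at \emph{crossing} $i$. For $\sigma\in\{0,1\}^{2t}$, form $H_\sigma$ by exchanging the forward ends of the two joints at every crossing $i$ with $\sigma_i=1$. Renaming the copies of the later pieces moves an exchange to the end of the paths. Thus $H_\sigma\cong H$ for even $|\sigma|$ and $H_\sigma\cong H'$ for odd $|\sigma|$, and
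\begin{equation}\label{eq:anti}
\emb(H)-\emb(H')=2^{1-2t}\sum_\sigma(-1)^{|\sigma|}\emb(H_\sigma).
\end{equation}

Partition the vertices outside the pieces and the tiny cycles into at most $2n^\alpha$ paths of $H$, called \emph{arcs}, each with at most $a$ vertices. The edges that are not joints and lie in no piece, arc, or tiny cycle are \emph{seams}. There are at most $3n^\alpha$ of them. Colour the odd pieces red, and colour the even pieces and the tiny cycles blue. Colour each arc red or blue by an independent fair coin.

A \emph{half} $\psi$ is an embedding in $G$ of the disjoint union of the pieces, arcs, and tiny cycles of one colour. Let $F_\psi$ be its image. Its \emph{interior} is the image of those vertices of its arcs that are at distance more than $k$ from both ends of their arc.

Crossings $2i-1$ and $2i$ form \emph{block} $i$, for $1\le i\le t$. The four joints of a block have four \emph{ends} of each colour. The \emph{tail} of an end consists of the $k$ nearest edges of its piece, listed starting from the end. A \emph{link} of a half is the image either of a tail edge or of a pair of ends in one block.

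At each vertex of $G$, fix a partition of the incident edges into two classes of nearly equal size. A tail edge is assigned the first class at its vertex nearer the end, and the second class at its other vertex. A pair of ends is assigned the second class at both. A \emph{bypass} of a link $uu'$ is a path $u\,y_1y_1'\dots y_ky_k'\,u'$ of $G$ such that all $y_i,y_i'$ lie in the interior, exactly the ports $y_iy_i'$ lie in $F_\psi$, and the two end edges are in the assigned classes.

We \emph{decorate} a half by choosing independently a uniform bypass $\gamma_\lambda$ for each link $\lambda$ that has one. Put
\[
w=(d-2)^{k+1}/n,\qquad\kappa=d^{c/100}.
\]
A decorated half is \emph{good} if it has a set $\cL$ of links with the following properties.
\begin{itemize}
\item[(a)] Every link in $\cL$ has at least $w/10$ bypasses.
\item[(b)] The $k|\cL|$ ports of the $\gamma_\lambda$, $\lambda\in\cL$, are at distance more than $k$ from each other in $F_\psi$.
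\item[(c)] Let $\lambda\in\cL'\subseteq\cL$ and flip the bypasses of $\cL'$. Then the interior contains at most $\kappa w/d$ paths of length $2k-1$ that join the vertices $y_1,y_k'$ of $\gamma_\lambda$ and alternate between non-edges and edges of the new graph, beginning with a non-edge.
\item[(d)] At least $3t/4$ blocks are \emph{free}. This means that $\cL$ contains two links pairing off the four ends and, for each end and each $j\le k$, all but at most $cj/100$ of the first $j$ edges of its tail.
\end{itemize}
Fix one such $\cL$ for every good decorated half. It is essential that none of these notions refers to the other half.

\begin{lemma}\label{lem:good}
Fix an embedding of $H_\sigma$ with typical image. With probability at least $1-n^{-\varepsilon}$ over the colouring and the decorations, both of its halves are good.
\end{lemma}

We prove this in Appendix~\ref{sec:good}. The reason is that in a typical 2-factor the ports of a bridge lie on different arcs and so receive independent colours. A second moment computation then shows that most links have about the expected number of bypasses.

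\subsection{The bilinear estimate}

Let $\pi\ge0$ be a function on $N$-tuples of $k$-step walks in $G$. Let $W(x)$ be its sum over the tuples whose final vertices are $x\in V(G)^N$. For $\mathbf j\in[k]^N$, split walk number $e$ into a \emph{suffix} of $j_e$ steps and the remaining \emph{prefix}, and put $\|\pi\|_{\mathbf j}=\sum_{\text{prefixes}}\max_{\text{suffixes}}\pi$.

\begin{lemma}\label{lem:norm}
$\displaystyle\|W\|_2\le(2/\sqrt n)^{N}\sum_{\mathbf j\in[k]^N}\|\pi\|_{\mathbf j}\prod_{e=1}^Nd^{\,j_e-c(j_e-1)/2}$.
\end{lemma}

\begin{proof}
Let $N=1$. Let $f_j(v)$ be $d^j$ times the part of $\|\pi\|_j$ that comes from prefixes ending at $v$, with $f_0=W$. Then $f_j\le d^{-1}Af_{j+1}$ pointwise, so (E1) gives
\[
\|f_j\|_2\le n^{-1/2}\|f_{j+1}\|_1+d^{-c}\|f_{j+1}\|_2.
\]
Iterate, and finish with $\|f_k\|_2\le\|f_k\|_1$ and $d^{-ck/2}\le n^{-1/2}$.

For general $N$, fix the first walk $\omega$, and let $\pi'(\omega)$ be the $\ell^2$ norm of the resulting function of the other final vertices. By the triangle inequality, $\|W\|_2\le\|W'\|_2$, where $W'$ is formed from $\pi'$. Apply the case $N=1$ to $\pi'$, bound $\pi'(\omega)$ by induction, and move the maximum inside the sums.
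\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
In \eqref{eq:anti}, weight each embedding by the probability that both its halves are good. By Lemma~\ref{lem:good}, the change is bounded by the first three terms of the claim. It remains to bound the weighted sum by $e^{-t}z_0Z$ for each fixed colouring.

\textit{The bilinear form.} Take two halves with complementary vertex sets that send the seams to edges. Summing over $\sigma$ with signs gives the product, over all crossings, of
\[
\Delta(x,x';y,y')=A(x,y)A(x',y')-A(x,y')A(x',y),
\]
where $x,x'$ are the images of the red ends and $y,y'$ those of the blue ends. The operator $\Delta$ vanishes on symmetric tensors and equals $2A\otimes A$ on antisymmetric ones. So $\|\Delta\|\le2d^{2-c}$.

Split the sum according to the two sets of free blocks, and choose a set $J$ of $m=t/2$ blocks free in both halves. At the crossings outside $J$, bound $|\Delta|$ by the sum of its two terms and fix one of them. These choices cost a factor $2^{O(t)}$. Next fix the red vertex set $S$ and the \emph{pins}, meaning the images of the ends of the seams and of the joints outside $J$. All these seams and joints must map to edges. The two halves are now independent, so it suffices to bound
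\begin{equation}\label{eq:bilinear}
2^{O(t)}\,d^{(2-c)2m}\sum_{S,\ \text{pins}}\|W_{\rm red}\|_2\,\|W_{\rm blue}\|_2 .
\end{equation}
Here $W_\chi(x)$ counts the halves of colour $\chi$ whose $4m$ ends in $J$ map to $x$, each weighted by the probability that it is good with all blocks of $J$ free. Let $\pi_\chi$ be the same count with the images of the $4m$ tails prescribed, regarded as walks towards the ends.

\textit{Releasing the suffixes.} Fix $\mathbf j$ and the tails. For a decorated half counted by $\pi_\chi$, let $\cL'$ consist of two links of $\cL$ pairing off the ends in each block of $J$, together with all suffix edges in $\cL$. Delete those suffix edges and flip the bypasses of $\cL'$. In the resulting graph $F^*_\chi$ the ends in $J$ have degree two, and the other degrees are unchanged. By (b), every new edge is followed by $k$ untouched edges of an arc, so no new edge can lie on a tiny cycle. Let $R_\chi$ be the number of graphs $F_\chi^*$ that arise from the given $S$, pins, and prefixes, with any suffixes.

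We count the ways back. The graph $F_\chi^*$, the pins, and the tails determine the pieces, the tiny cycles, and the vertices within distance $k$ of the ends of arcs. Hence they determine the interior. There are at most $3^m\prod_e2^{j_e}$ choices of $\cL'$. Each bypass has at most four choices for its end edges and then, by (c), at most $\kappa w/d$ choices for the rest. By (a), it was selected with probability at most $10/w$. Finally, $F_\psi$ and the ends of its paths determine $\psi$ in $z_\chi$ ways, where $z_{\rm red}=1$ and $z_{\rm blue}=z_0$. Using (d), we get
\begin{equation}\label{eq:oneshot}
\pi_\chi\le z_\chi R_\chi\,3^m(40\kappa/d)^{2m}\prod_e(80\kappa^2/d)^{j_e}.
\end{equation}

\textit{Reassembling.} The union of $F^*_{\rm red}$, $F^*_{\rm blue}$, the seams, and the joints outside $J$ is a 2-factor $F^*$ of $G$, and all its tiny cycles are blue. Without the joints in $J$ and the suffixes, the two chosen paths fall into $4m+2$ paths of known lengths. Each has at most $2n$ positions in $F^*$, and so does each seam. These positions determine the prefixes, the pins, and all changes of colour along $F^*$. They leave at most $2^{X^*(F^*)}$ choices for $S$. By Lemma~\ref{lem:tail}, for fixed suffix lengths,
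\begin{equation}\label{eq:reassemble}
\sum_{S,\ \text{pins, prefixes}}R_{\rm red}R_{\rm blue}\le(2n)^{4m+2+3n^\alpha}Z\,\E2^{X^*}\le2^{O(t)}n^{4m}Z .
\end{equation}

Apply Lemma~\ref{lem:norm} with $N=4m$ to both colours, and insert \eqref{eq:oneshot} and \eqref{eq:reassemble}. The powers of $n$ cancel, and \eqref{eq:bilinear} is at most
\[
2^{O(t)}z_0Z\,d^{(2-c)2m}\Bigl(\frac\kappa d\Bigr)^{4m}\Bigl(\sum_{j\ge1}d^{-c(j-1)/2}(80\kappa^2)^j\Bigr)^{8m}
\le2^{O(t)}z_0Z\,\bigl(d^{-2c}\kappa^{20}\bigr)^m.
\]
Since $d^{-2c}\kappa^{20}=d^{-9c/5}$, this is at most $e^{-t}z_0Z$ for large $d$.
\end{proof}

\begin{remark}
An alternating walk confined to one colour has about $d-2$ continuations per port. For $d=3$ this branching is critical, so better constants would not extend the argument to cubic graphs.
\end{remark}

\section{The distribution of the long cycles}\label{sec:long}

For a partition $\tau$ with $m_\ell$ parts equal to $\ell$, put $z_\tau=\prod_\ell(2\ell)^{m_\ell}m_\ell!$. The Ewens law with parameter $\frac12$ is proportional to $1/z_\tau$ \cite{abt}. Let $T$ be the partition of $n$ into the cycle lengths of $F$. Form $\widetilde T$ by keeping the short parts of $T$ and resampling the others: if their sum is $m$, replace them by an Ewens partition of $m$ conditioned to have all parts greater than $L$.

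\begin{theorem}\label{thm:ewens}
Fix $c,\beta,K$ and $d\ge d_0(c,\beta,K)$. For all large $n$, every $d$-regular $c$-expander on $n$ vertices, and every set $\mathcal A$ of partitions,
\[
\bigl|\Prob(T\in\mathcal A)-\Prob(\widetilde T\in\mathcal A)\bigr|\le n^{-\varepsilon/3}\,\Prob(\widetilde T\in\mathcal A)+n^{-K}.
\]
\end{theorem}

\begin{proof}
Identify a partition into parts of size at least three with a 2-regular graph, so that $\Prob(T=\tau)=\emb(\tau)/(z_\tau Z)$. Let $\mathcal T$ be the set of those with at most $\frac12n^{\varepsilon/2}$ parts in $(k,L]$ and at most $\frac12n^{\varepsilon/2}$ long parts. The partitions of $m\le n$ into $x$ parts have total weight at most $(\log n)^x/x!$, while the one-part partition has weight $1/(2m)$. So the resampling produces too many long parts with superpolynomially small probability, uniformly in $m$. By this and Lemma~\ref{lem:tail}, we may disregard partitions outside $\mathcal T$.

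Given $\tau\in\mathcal T$, merge its long parts one at a time into a single growing part. This gives $\tau=\tau_0,\tau_1,\dots$, ending at a partition $\tau^\circ$ that depends only on the short parts of $\tau$. Proposition~\ref{prop:merge} yields
\begin{equation}\label{eq:type}
\Prob(T=\tau)=\bigl(1+O(n^{-\varepsilon/2})\bigr)\frac{\emb(\tau^\circ)}{z_\tau Z}+O\Bigl(ne^{-t}+\sum_i\frac{\at(\tau_i)}{z_\tau Z}\Bigr).
\end{equation}

We sum the additive errors. The first term is negligible because $|\mathcal T|\le(n+1)^{k+n^{\varepsilon/2}}$. If a partition $\tau'$ occurs among the $\tau_i$, then $\tau$ arises from it by replacing one part $m$ with a partition $\nu$ of $m$, and $1/z_\tau\le2n/(z_{\tau'}z_\nu)$. Moreover $\sum_\nu1/z_\nu=[x^m](1-x)^{-1/2}\le1$. The second terms therefore sum to $O(n^2)\sum_{\tau'}\at(\tau')/(z_{\tau'}Z)$, which is $O(n^{-K-1})$ by Lemma~\ref{lem:typical}.

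For given short parts, the main term of \eqref{eq:type} is proportional to the Ewens weight of the long parts, so resampling preserves it. Hence $\Prob(\widetilde T=\tau)$ has the same main term, with the same relative error and total additive error $O(n^{-K-1})$. Now sum over $\tau\in\mathcal A$.
\end{proof}

Let $H_L=\sum_{\ell\le L}1/\ell$. Uniformly for $\frac12\le u\le2$ and $\sqrt n\le m\le n$, we have
\begin{equation}\label{eq:coef}
f_m(u):=[x^m]\exp\Bigl(\frac u2\sum_{\ell>L}\frac{x^\ell}{\ell}\Bigr)=\bigl(1+o(1)\bigr)\frac{m^{u/2-1}}{\Gamma(u/2)}\,e^{-uH_L/2}.
\end{equation}
Indeed, the generating function is $(1-x)^{-u/2}\sum_je_jx^j$, where $\sum_je_j=e^{-uH_L/2}$ and $\sum_j|e_j|e^{j/L}=O(L^3)$. The terms with $j>L\log^2n$ are negligible. For the others, the coefficients of $x^{m-j}$ and $x^m$ in $(1-x)^{-u/2}$ differ by a factor $1+O(j/m)$. The relative error is thus $O(L^5\log^2n/m)$.

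\begin{corollary}\label{cor:pd}
Fix $d\ge d_0(c,\beta)$. Along any sequence of $d$-regular $c$-expanders, the ordered cycle lengths of $F$, divided by $n$, converge in distribution to $\mathrm{PD}(\frac12)$. The number of long cycles is asymptotically normal with mean and variance $\frac12\log(n/L)$, and is asymptotically independent of the short cycle lengths.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:paths} and \eqref{eq:basic}, the expected total length of the short cycles is $\lesssim n^{1-c^2}+L$. So $m=n-o_p(n)$, and by Theorem~\ref{thm:ewens} we may work with $\widetilde T$ given $m$.

A size-biased long part equals $\ell>L$ with probability $f_{m-\ell}(1)/(2mf_m(1))$. By \eqref{eq:coef}, $\ell/m$ tends to the $\mathrm{Beta}(1,\frac12)$ law. The remaining parts have the same kind of law with $m-\ell$ in place of $m$. This is the stick-breaking description of $\mathrm{PD}(\frac12)$ \cite{abt}.

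The number of long parts has generating function $f_m(u)/f_m(1)$. Putting $u=\exp(s/\sqrt{\log n})$ in \eqref{eq:coef} gives the normal limit, uniformly for $m\ge n/2$.
\end{proof}

\section{Short cycles of $G$ and the probability of a Hamilton cycle}\label{sec:short}

In this section $\beta=c^3/10^4$ and $K=1$. Put $p_\ell=1/((d-1)^\ell+(-1)^\ell)$ and
\[
\Lambda(G)=\prod_{\ell}e^{1/(2\ell)}(1-p_\ell)^{N_\ell},\quad
\mu(G)=\tfrac12\log n+\sum_{\ell}\Bigl(N_\ell p_\ell-\frac1{2\ell}\Bigr),\quad
v(G)=\mu(G)-\sum_\ell N_\ell p_\ell^2,
\]
where $1\le\ell\le\log n$ in each case.

\begin{theorem}\label{thm:ham}
Fix $d\ge d_0(c)$. Along any sequence of $d$-regular $c$-expanders satisfying
\begin{equation}\label{eq:few}
\sum_{\ell\le\log n}N_\ell(d-1)^{-\ell}\le\beta\log n,
\end{equation}
we have
\[
\Prob(X=1)=\bigl(1+o(1)\bigr)\,\tfrac12\sqrt{\pi/n}\;\Lambda(G)\qquad\text{and}\qquad\frac{X-\mu(G)}{\sqrt{v(G)}}\Longrightarrow N(0,1).
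\]
\end{theorem}

\begin{proof}
Let $C$ range over the short cycles of $G$, write $p_C=p_{|C|}$, and let $Y$ be the number of short cycles of $F$. We first show that, uniformly for complex $|u|\le1$,
\begin{equation}\label{eq:bernoulli}
\phi(u):=\E u^Y=\bigl(1+o(1)\bigr)\Pi(u),\qquad\text{where }\Pi(u)=\prod_C\bigl(1+(u-1)p_C\bigr).
\end{equation}

\textit{Counting cycles.} Apply \eqref{eq:basic} to the last $\min(\ell,k)$ steps of a non-backtracking walk of length $\ell$. The number of such walks with given ends is
\begin{equation}\label{eq:nb}
\lesssim(d-1)^\ell\bigl(n^{-1}+d^{-c\ell}\bigr).
\end{equation}
With \eqref{eq:few}, this gives $\sum_Cp_C\lesssim L$. Lemma~\ref{lem:paths} similarly gives $\E Y\lesssim L$ and $\E Y^2\lesssim L^2$.

Let $B$ be the non-backtracking matrix of $G$. The Ihara--Bass formula \cite{bass} states that
\begin{equation}\label{eq:ihara}
\det(I-zB)=(1-z^2)^{(d-2)n/2}\det\bigl(I-zA+(d-1)z^2I\bigr).
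\end{equation}
So the eigenvalues of $B$ other than $d-1$ have modulus at most $d^{1-c}$, and $\tr B^\ell=(1+O(1/n))(d-1)^\ell$ for $\ell\ge\log n$. A walk counted by $\tr B^\ell$ that is not a cycle splits into a cycle and a closed walk of length at least $\ell/2$. For $g\le\ell\le L$, there are $\lesssim L^3n^{-c^2/2}(d-1)^\ell$ such walks by \eqref{eq:nb}. Hence
\begin{equation}\label{eq:cyclecount}
N_\ell\,p_\ell=\frac{1+O(n^{-c^2/4})}{2\ell}\quad(\log n<\ell\le L),\qquad\text{and so}\qquad\sum_Cp_C\le3\beta\log n.
\end{equation}

\textit{Exceptional cycles.} Put $\rho=\lfloor(c^2/20)\log_dn\rfloor$. Call $C$ \emph{isolated} if its $\rho$-neighbourhood induces no other cycle. Call two distinct short cycles \emph{near} if their distance is at most $\rho$. We claim that
\begin{equation}\label{eq:exceptional}
\sum_{C\text{ not isolated}}\bigl(p_C+\Prob(C\subseteq F)\bigr)+\sum_{C,C'\text{ near}}\bigl(p_Cp_{C'}+\Prob(C\cup C'\subseteq F)\bigr)\lesssim L^3n^{-c^2/10}.
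\end{equation}
Build each configuration in two stages. Of two near cycles one, say $C$, has length at least $g/2$ by (E2). We choose first $C'$ and a vertex of $C$ close to it, and then $C$. If $C$ is not isolated, then again $|C|\ge g/2$, and breadth-first search from $C$ finds one of two things. The first is a cycle $C'$ of length at most $2\rho+1$ near $C$, and then we proceed as before. The second is a path of length at most $2\rho+1$ with both ends on $C$. Then we choose first this path and the shorter side of $C$, and afterwards the longer side.

In each case the first stage contributes $\lesssim L^2d^{3\rho}$. The second adds a path of length at least $g/4$ with prescribed ends, and contributes $\lesssim Ln^{-c^2/4}$. For the weights $p_C$ these bounds follow from \eqref{eq:few} and \eqref{eq:nb}. For the probabilities we also use Lemma~\ref{lem:paths}, placing paths shorter than $k$ in $E$. This proves \eqref{eq:exceptional}.

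\textit{An exact switching.} Let $C$ be isolated, of length $\ell$. The \emph{state} of a 2-factor is its set of edges meeting $C$. A state $s$ contains an even number $2h$ of edges leaving $C$; pair them in a fixed way. Starting from a 2-factor containing $C$, choose for each pair a bridge having these two end edges. There are $(1+O(n^{-3}))2b^{k-1}/n$ choices per pair. If all the interior vertices are distinct and off $C$, then flipping the bridges and deleting $C\setminus s$ gives a 2-factor with state $s$. The inverse operation chooses disjoint alternating paths with $2k-1$ steps, avoiding $C$, between the outer ends of the pairs. There are $(1+O(n^{-3}))(d-2)b^{k-1}/n$ candidate walks per pair.

In either direction, the walks begin by moving away from $C$ along disjoint branches, up to distance $\rho$. Each later position equals a given vertex with probability $\lesssim n^{-c^3/40}$, by \eqref{eq:mix}. A cycle within one walk either has length at least $\rho/2-1$, when \eqref{eq:mix} applies, or begins after time $\rho/2$, when Lemma~\ref{lem:self} applies. So uniform choices are invalid with probability at most some $\eta\lesssim L^2n^{-c^3/80}$, and we may assume $\eta\ge1/n$. It follows that
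\[
\Prob(\text{state }s)=\bigl(1+O(\eta)\bigr)\Bigl(\frac2{d-2}\Bigr)^h\,\Prob(C\subseteq F).
\]
Recording which edges of $C$ lie in $s$ leads to the transfer matrix of \cite{ah}:
\[
\sum_s\Bigl(\frac2{d-2}\Bigr)^{h}=\tr\begin{pmatrix}1&\sqrt{2(d-2)}\\ \sqrt{2(d-2)}&d-3\end{pmatrix}^{\ell}=(d-1)^\ell+(-1)^\ell .
\]
Thus $\Prob(C\subseteq F)=(1+O(\eta))p_C$.

Choose $s$ with its law under $\Prob$, and then a uniform valid switching. Up to total variation $O(\eta)$, this couples $\Prob$ with $\Prob(\cdot\mid C\subseteq F)$, and the walks are uniform given $s$ and either 2-factor. Let $Y_C$ count the short cycles other than $C$. The two values of $Y_C$ agree unless one of the 2-factors has a short cycle near $C$, or has a more distant short cycle that meets a walk. Given that 2-factor, the last event has probability $\lesssim L^2Yn^{-c^3/40}$. Multiply by $\Prob(C\subseteq F)$ and sum over $C$. Using \eqref{eq:exceptional} and the bounds on $\E Y$ and $\E Y^2$, we get
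\[
\sum_C\bigl|\E[1_{C\subseteq F}\,u^{Y_C}]-p_C\,\E u^{Y_C}\bigr|\le n^{-c^3/100}.
\]
Now $\phi'(u)=\sum_C\E[1_{C\subseteq F}u^{Y_C}]$, and for each $C$ we have $\phi(u)=\E u^{Y_C}+(u-1)\E[1_{C\subseteq F}u^{Y_C}]$. Therefore $\phi'=\phi\,\Pi'/\Pi+O(n^{-c^3/100})$. By \eqref{eq:cyclecount}, $|\Pi|\ge n^{-9\beta}$ on the unit disk. Integrating $(\phi/\Pi)'$ from $u=1$ proves \eqref{eq:bernoulli}.

\textit{Conclusion.} By \eqref{eq:bernoulli} and \eqref{eq:cyclecount}, $\Prob(Y=0)=(1+o(1))\Lambda(G)e^{-H_L/2}$. Theorem~\ref{thm:ewens} and \eqref{eq:coef} give
\[
\Prob(X=1)=\bigl(1+o(1)\bigr)\frac{\Prob(Y=0)}{2nf_n(1)}+O(n^{-1})=\bigl(1+o(1)\bigr)\,\tfrac12\sqrt{\pi/n}\;\Lambda(G),
\]
since $\Lambda(G)\ge n^{-3\beta}$. On the unit circle, \eqref{eq:bernoulli} shows that $Y$ is asymptotically normal with mean $\sum_Cp_C$ and variance $\sum_Cp_C(1-p_C)\to\infty$. Adding the long cycles, by Corollary~\ref{cor:pd} and \eqref{eq:cyclecount}, gives the second assertion.
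\end{proof}

\begin{corollary}\label{cor:trees}
If, in Theorem~\ref{thm:ham}, the girth is at least $\log\log n$, then
\[
\Prob(X=1)=\bigl(1+o(1)\bigr)\,\tfrac12\sqrt{\pi(d-2)\st(G)\,s_d^{-n}}.
\]
\end{corollary}

\begin{proof}
Here $\sum_Cp_C^2=o(1)$. By (E2), a walk counted by $\tr B^\ell$ with $\ell<g$ goes repeatedly round one cycle. Together with the count of the other walks before \eqref{eq:cyclecount}, this gives
\[
\log\Lambda(G)=\sum_{\ell\ge1}\frac{1-(d-1)^{-\ell}\tr B^\ell}{2\ell}+o(1)=\frac12\log\prod_{x}\Bigl(1-\frac x{d-1}\Bigr)+o(1),
\]
where $x$ runs over the eigenvalues of $B$ other than $d-1$. By the matrix-tree theorem, the nonzero eigenvalues of $dI-A$ have product $n\st(G)$. So \eqref{eq:ihara} evaluates the last product as $(d-2)\,n\st(G)\,s_d^{-n}$.
\end{proof}

\begin{remark}
In a random regular graph $\E N_\ell=O_d((d-1)^\ell/\ell)$ for $\ell\le\log n$, so \eqref{eq:few} holds with high probability. Replacing the $N_\ell$ by their Poisson limits turns $\frac12\sqrt\pi\,\Lambda(G)$ into the limit variable of \cite{ah}. On every graph covered by Theorem~\ref{thm:ham}, the scheme of \cite{fjmrw} needs $(2+o(1))\sqrt{n/\pi}/\Lambda(G)$ uniform 2-factors in expectation. Section~\ref{sec:long} applies to the non-bipartite graphs of \cite{lps} of large degree, but we do not claim that they satisfy \eqref{eq:few}.
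\end{remark}

\appendix

\section{Most halves are good}\label{sec:good}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Let $F$ be the image of the embedding, and identify pieces and arcs with their images. The pieces and joints form two paths $I_1,I_2\subseteq F$, each with $q$ vertices. We use only links whose two vertices lie on the same one of these paths. Fix a colour and $I\in\{I_1,I_2\}$. Block $i$ has $2k+1$ links on $I$, all within $2k+2$ steps of a middle vertex $r_i$ of its red piece. Two links that share a vertex are assigned different classes there.

Let $V_0$ be the set of vertices of arcs within distance $k$ of an end of their arc. Let $\delta_i$ be the total weight of the lassos at $r_i$, the $I_1$- or $I_2$-degenerate forks at $r_i$, and the forks at $r_i$ that meet $V_0$. Since $F$ is typical and $|V_0|\lesssim n^\alpha$,
\begin{equation}\label{eq:delta}
\sum_i\delta_i\lesssim tn^{-3\varepsilon}.
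\end{equation}
So $\delta_i\le n^{-2\varepsilon}$ for all but $o(t)$ blocks. Call these blocks \emph{ordinary}.

\textit{Bridges and returns.} For a link $\lambda$, let $\gamma$ be uniform among the bridges joining its vertices with end edges in the assigned classes. There are $2^kw_\lambda$ of these, where $w/5\le w_\lambda\le w$. The bypasses of $\lambda$ are those that are paths with all their ports in the interior of the half.

Suppose that $\gamma$ is a path with its ports off $I_1\cup I_2$, and flip it. A \emph{return} is a path of length $2k-1$ from $y_1$ to $y_k'$ that avoids $I_1\cup I_2$ and alternates in the new graph, beginning with a non-edge. Give each return the \emph{mass} $n/((d-2)b^{k-1})$. Then (c) holds for $\lambda$ as long as the returns inside the interior have mass at most $2^{-k}\kappa$, whichever other bypasses are flipped.

A return is \emph{plain} if it shares $s_1\le k/4$ initial and $s_2\le k/4$ final edges with $\gamma$ and is otherwise disjoint from it. Its middle part is then an alternating walk of $F$ itself. By \eqref{eq:mix}, the plain returns with given $s_1,s_2$ have mass at most
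\begin{equation}\label{eq:plain}
2(d-2)^{-\lceil s_1/2\rceil-\lceil s_2/2\rceil}.
\end{equation}

\textit{Legs.} Take one or two independent bridges for links of block $i$, each possibly with a plain return counted with its mass. Mark two of their positions other than the ends of the bridges. We can delete $k/4$ consecutive steps from each bridge and from each middle part so that both marks remain joined to $r_i$. The joining walks, or \emph{legs}, run along $I$, then along a bridge, and then possibly along a middle part. A single mark on a bridge or middle part is reached from its nearer end. Legs do not backtrack, so either their union is a fork or initial segments of them form a lasso.

By the cutting rule, the measure of the event that the legs begin by tracing a given fork or lasso is $\lesssim$ its weight. A leg that meets a tiny cycle extends to a lasso of no smaller weight. Summing over the $O(k^2)$ pairs of marks, we see that the system is \emph{clean} outside a set of measure $\lesssim\delta_i$. Clean means that every marked vertex lies on an arc and outside $V_0$, and that two marked vertices are within distance $a$ in $F$ only if their legs use the same chords.

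\textit{Moments.} Let $\Phi_\lambda$ be the number of bypasses of $\lambda$ divided by $w_\lambda$. This is $2^k$ times the probability, given the colouring, that $\gamma$ is a bypass. The ports of a clean bridge lie on $k$ different arcs, so it is a bypass with probability exactly $2^{-k}$ over the colouring. Two bridges of $\lambda$ forming a clean pair share $s$ arcs, where $s$ is at most the number of their common initial and final chords. For $j\le k/2$, that number is at least $j$ with probability $O((j+1)(d-2)^{-j})$. Hence $2^s$ has mean $1+O(1/d)$, and in an ordinary block
\[
\E(\Phi_\lambda-1)^2=O(1/d).
\]

Let $\Psi(\gamma)$ be $2^k$ times the mass of the plain returns of $\gamma$ inside the interior. Let $\Psi_\lambda$ be the average over $\gamma$ of $2^k\Psi(\gamma)1\{\gamma\text{ is a bypass}\}$. The middle part of a plain return has at least $k-1-(s_1+s_2)/2$ edges of $F$. In a clean system all of these, except possibly the first and the last, lie on different arcs not met by $\gamma$. Multiplying \eqref{eq:plain} by $2^{3+(s_1+s_2)/2}$ and summing gives $\E\Psi_\lambda=O(1)$ in an ordinary block.

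Say that $\lambda$ \emph{fails} if $\Phi_\lambda<\frac12$ or $\Psi(\gamma_\lambda)>\kappa-1$. Given the colouring, links fail independently, with probability at most
\[
\xi_\lambda=\min\bigl\{1,\ 2|\Phi_\lambda-1|+4\Psi_\lambda/\kappa\bigr\}.
\]
In an ordinary block, $\E\xi_\lambda=O(1/\kappa)$.

\textit{Interference.} In this step we keep only the links, on either path, with $\Phi_\lambda\ge\frac12$. Given the colouring, their bypasses are independent, each with law at most $2^{k+1}$ times that of $\gamma$. So in bounds of the form $\lesssim$ involving two of them, we may treat them as uniform bridges.

A \emph{side walk} of $\gamma_\lambda$ is an alternating walk of $F$ with at most $k$ steps that leaves $\gamma_\lambda$ at a port, within $k/4+1$ steps of either end. Let $D_\lambda$ be the total weight of the self-avoiding side walks that end at a port of $\gamma_\lambda$ or of another bypass. Add $1$ to $D_\lambda$ if some port of $\gamma_\lambda$ is within distance $k$ in $F$ of another port, of the same or a different bypass. We claim that
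\begin{equation}\label{eq:interference}
\sum_{\lambda\text{ on }I}\E D_\lambda\lesssim tn^{-3\varepsilon}.
\end{equation}
If both bypasses belong to block $i$ on $I$, the two legs to the meeting give a lasso or a degenerate fork, and contribute $\lesssim\delta_i$. Otherwise follow the first leg until, after leaving $I$, it first comes within distance $k$ in $F$ of a port of the other bypass. Go along $F$ to the nearest such port, and then along that bypass to its nearer end. This non-backtracking walk leaves $I$ by a chord and ends on $I_1\cup I_2$. So it begins with a lasso or is a degenerate fork. Its contribution is $\lesssim$ its weight by the cutting rule, and its final vertex lies in at most two links. Thus \eqref{eq:delta} gives \eqref{eq:interference}.

Now flip any family of bypasses with disjoint ports that includes $\gamma_\lambda$. Off $I_1\cup I_2$, the edge step of the new graph is dominated by a doubly stochastic matrix, and the non-edge step by $A/(d-2)$. So the returns with a given initial or final segment of at most $k$ steps have mass $\lesssim d^{-s}$, where $s$ counts the non-edges in that segment. In particular, those sharing more than $k/4$ initial or final edges with $\gamma_\lambda$ have mass $\lesssim d^{-k/8}$.

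Any other return is either a plain return, or has a vertex of its middle part on a flipped bypass. In the second case, read it from the end nearer that vertex. It follows $\gamma_\lambda$ and then a side walk up to the first such vertex. These returns therefore have mass $\lesssim D_\lambda$.

Call $\lambda$ \emph{spoilt} if $D_\lambda>n^{-\varepsilon/2}$. Let $\cL$ consist of the links on $I_1$ or $I_2$ that neither fail nor are spoilt. For these links the returns that are not plain have mass at most $2^{-k}$, so (a), (b), and (c) hold. By \eqref{eq:interference} and Markov's inequality, at most $t/100$ links on $I$ are spoilt, with probability at least $1-n^{-2\varepsilon}$.

\textit{Concentration.} For an arc $P$, let $\nu_\lambda(P)$ be the probability that $\gamma$ meets $P$, plus the expected mass of its plain returns that meet $P$. Recolouring $P$ changes $\xi_\lambda$ by $\lesssim\nu_\lambda(P)$. For distinct links $\lambda,\lambda'$ of block $i$ on $I$, we have
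\begin{equation}\label{eq:influence}
\sum_P\nu_\lambda(P)\lesssim1,\qquad\sum_P\nu_\lambda(P)\nu_{\lambda'}(P)\lesssim\delta_i,\qquad\sum_{\lambda\text{ on }I}\nu_\lambda(P)\lesssim tn^{-3\varepsilon}.
\end{equation}
The first bound is immediate. The second holds because the legs of distinct links begin with different chords, so in a clean system they end on different arcs. The third is typicality with $I'=P$.

Suppose that two functions of independent coins change by at most $o_P$ and $o'_P$ when coin $P$ is turned. Expanding in martingale differences bounds their covariance by $\sum_Po_Po'_P$. Let $B_\lambda$ be indicators that dominate the failures and, given the colouring, are independent with means $\xi_\lambda$. By \eqref{eq:influence}, two of them in the same ordinary block have covariance at most $n^{-\varepsilon}$.

Call a block \emph{lost} on $I$ if $B_\lambda=1$ for its pair of ends, or if, for some $j$, more than $cj/100$ of the first $j$ indicators of one of its two tails equal $1$. In the second case the same holds, with $cj/200$, for some $j$ of the form $\min(2^h,k)$. By Chebyshev's inequality, an ordinary block is lost with probability
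\[
O(1/\kappa)+\sum_{h\le1+\log_2k}O\bigl(2^{-h}/\kappa+n^{-\varepsilon}\bigr)\le\tfrac1{100}.
\]
Given the colouring, blocks are lost independently, with probabilities that are 1-Lipschitz in each $\xi_\lambda$. By \eqref{eq:influence}, the number of lost blocks has variance
\[
\lesssim t+\sum_P\Bigl(\sum_{\lambda\text{ on }I}\nu_\lambda(P)\Bigr)^2\lesssim t^2n^{-3\varepsilon}.
\]
It is therefore at most $t/20$, with probability at least $1-n^{-2\varepsilon}$.

A block that is not lost and has no spoilt link, on either path, is free. So (d) holds for both colours with probability at least $1-8n^{-2\varepsilon}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ah} K. Adler and S. Haber, The number of cycles in a random 2-factor of a random regular graph, arXiv:2611.24574.
\bibitem{abt} R. Arratia, A. D. Barbour, and S. Tavar\'e, \emph{Logarithmic Combinatorial Structures}, European Mathematical Society, 2003.
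\bibitem{bhj} A. D. Barbour, L. Holst, and S. Janson, \emph{Poisson Approximation}, Oxford University Press, 1992.
\bibitem{bass} H. Bass, The Ihara--Selberg zeta function of a tree lattice, \emph{Internat. J. Math.} 3 (1992).
\bibitem{bj} D. Brada\v{c} and O. Janzer, Hamiltonicity of regular sublinear expanders, arXiv:2605.15043.
\bibitem{christoph} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel, and A. M\"uyesser, Cycle-factors of regular graphs, preprint, 2025.
\bibitem{dmoz} D. Doron, D. Moshkovitz, J. Oh, and D. Zuckerman, Almost Chor--Goldreich sources and adversarial random walks, \emph{Proc. STOC}, 2023.
\bibitem{dmmps} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy, and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.
\bibitem{eno} F. Ebrahimnejad, A. Nagda, and S. Oveis Gharan, Counting and sampling perfect matchings in regular expanding non-bipartite graphs, arXiv:2103.08683.
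\bibitem{friedman} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{fjmrw} A. Frieze, M. Jerrum, M. Molloy, R. Robinson, and N. Wormald, Generating and counting Hamilton cycles in random regular graphs, \emph{J. Algorithms} 21 (1996).
\bibitem{gk} D. Gamarnik and D. Katz, A deterministic approximation algorithm for computing a permanent of a 0,1 matrix, arXiv:math/0702039.
\bibitem{guw} C. Goldschmidt, D. Ueltschi, and P. Windridge, Quantum Heisenberg models and their probabilistic representations, arXiv:1104.0983.
\bibitem{higuchi} S. Higuchi, Field theoretic approach to the counting problem of Hamiltonian cycles of graphs, arXiv:cond-mat/9711152.
\bibitem{kriv} M. Krivelevich, On the number of Hamilton cycles in pseudo-random graphs, arXiv:1111.6261.
\bibitem{ks} M. Krivelevich and B. Sudakov, Pseudo-random graphs, arXiv:math/0503745.
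\bibitem{ls} E. Lubetzky and A. Sly, Cutoff phenomena for random walks on random regular graphs, \emph{Duke Math. J.} 153 (2010).
\bibitem{lps} A. Lubotzky, R. Phillips, and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988).
\bibitem{muy} A. M\"uyesser, Hamiltonicity of mildly pseudorandom regular graphs, arXiv:2609.35766.
\bibitem{nahum} A. Nahum, J. T. Chalker, P. Serna, M. Ortu\~no, and A. M. Somoza, Length distributions in loop soups, arXiv:1308.0430.
\bibitem{rw} R. W. Robinson and N. C. Wormald, Almost all regular graphs are Hamiltonian, \emph{Random Structures Algorithms} 5 (1994).
\bibitem{schramm} O. Schramm, Compositions of random transpositions, \emph{Israel J. Math.} 147 (2005).
\end{thebibliography}

\end{document}
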